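\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\dist{\operatorname{dist}}
\def\dv{\operatorname{div}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cK{\mathcal K}
\def\cT{\mathcal T}
\def\cV{\mathcal V}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Semialgebraic Potentials]{Singular Continuous Spectrum and Semialgebraic Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Schr\"odinger operator with a bounded, slowly varying semialgebraic potential has no singular continuous spectrum, in any dimension and at any energy. The potential need not decay, and $x\cdot\nabla V$ need not be bounded. For an arbitrary bounded semialgebraic potential, we show that the singular continuous part of the spectral measure is carried by the eigenvalues of the transverse operators at infinity. For bounded interactions, this carries the theorem of Perry, Sigal and Simon from arrangements of linear subspaces to arbitrary real algebraic geometry.
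\end{abstract}

\maketitle

\section{Introduction}

Let $H_V=-\Delta+V$ be the Schr\"odinger operator in $L^2(\R^d)$ with a bounded real potential. Scattering theory rests on the expectation that $H_V$ has no singular continuous spectrum. Kiselev \cite{K} showed how easily this can fail. For any $h$ tending to infinity, he constructed a potential on the half-line with $|V(x)|\le h(x)/(1+x)$ and imbedded singular continuous spectrum, for which wave operators exist but are not asymptotically complete. In higher dimensions, Becker and Yang \cite{BY} recently found potentials that satisfy Simon's $L^2$ condition and have no continuous spectrum at all. Both constructions make a new choice at each of infinitely many scales. This leaves the question of what a potential given by a finite algebraic formula can do.

A set is \emph{semialgebraic} if it is a finite Boolean combination of sets $\{P>0\}$ with $P$ a polynomial. A map is semialgebraic if its graph is; it need not be continuous. In one dimension such a function is monotone near infinity, and the question belongs to the classical theory of Weidmann \cite{We}. In higher dimensions, the standard methods for excluding singular continuous spectrum are tied to straight or conic geometry. This is so for short and long range potentials \cite{Ag,La}, and for the many-body theory of Mourre \cite{Mou} and of Perry, Sigal and Simon \cite{PSS}. It is also so for the geometric versions of that theory \cite{Va,EMQV}, and for potentials homogeneous of degree zero \cite{He,ACH,HMV}. Curved unbounded interfaces have been treated under sign conditions on the normal \cite{Ei,JS}. A semialgebraic function, however, may change across paraboloids and cusps nested at many different scales. Even if it tends to zero, its commutator with the generator of dilations is usually unbounded and has no sign.

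Call a real function $W$ \emph{short range} if $|W(x)|\le C\la x\ra^{-1-\epsilon}$ for some $\epsilon>0$. Our first result is the following.

\begin{theorem}\label{slow}
Let $V$ be a bounded semialgebraic function on $\R^d$ such that $\sup_{|y|\le1}|V(x+y)-V(x)|\to0$ as $x\to\infty$. Let $W$ be short range. Then $H_{V+W}$ has no singular continuous spectrum. Its spectrum is purely absolutely continuous outside a closed countable set, and $\sigma_{\rm ac}(H_{V+W})=[\liminf_{x\to\infty}V,\infty)$.
\end{theorem}

A simple example is the smoothed step across a parabola,
\[ V=g(1+g^2)^{-1/2},\qquad g=(x_2^2-x_1)\la x\ra^{-3/4}, \]
for which $x\cdot\nabla V$ is unbounded. The theorem includes the energies between $\liminf V$ and $\limsup V$, where the surface of classical turning points reaches infinity. Slow variation alone is not enough there: on the half-line, $V=\cos\sqrt x$ has purely singular spectrum in $[-1,1]$, see \cite{St}.

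If $V$ does not vary slowly, it can guide waves to infinity along tubes and layers. As in the many-body problem, the guided waves have thresholds.

\medskip\noindent{\bf Definition.} A number $\tau$ is a \emph{threshold} of $V$ if there are points $x_n\to\infty$, a subspace $T$ with $0<\dim T<d$, and a bounded function $U$ on $T^\perp$ with two properties. First, $V(x_n+\cdot)$ converges in $L^1_{\rm loc}$ to $U$, extended as a constant along $T$. Second, $\tau$ is an eigenvalue of $-\Delta+U$ in $L^2(T^\perp)$. We denote the set of thresholds by $\cT$, and the set of constants that arise as limits of $V(x_n+\cdot)$ by $\cT_0$.

\medskip
We also allow profiles that are not algebraic. Call $V$ \emph{tame} if $V=F\circ f$, where $f:\R^d\to\R^n$ is bounded and semialgebraic and $F\in C^2(\R^n)$ is real. Call an energy $E$ \emph{regular} for an operator $H$ if
\begin{equation}\label{lap}
\limsup_{z\to E,\ z\notin\R}\|\la x\ra^{-s}(H-z)^{-1}\la x\ra^{-s}\|<\infty\qquad\text{for every } s>1/2.
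\end{equation}
The spectrum is purely absolutely continuous near a regular energy. Our main theorem is

\begin{theorem}\label{main}
Let $W$ be short range and $H=H_{V+W}$.

{\rm (i)} If $V$ is bounded and semialgebraic, then all but countably many energies outside $\cT$ are regular. In particular, the singular continuous part of every spectral measure of $H$ is carried by $\cT$.

{\rm (ii)} If $V$ is tame, then every energy outside $\cT\cup\cT_0$ is either regular or an eigenvalue of $H$.
\end{theorem}

To see the relation with \cite{PSS}, let $v\in C^2(\R^l)$ satisfy $|\partial^\alpha v(y)|\le C\la y\ra^{-\epsilon-|\alpha|}$ for $|\alpha|\le2$. Put $\iota(y)=y|y|^{-1-\gamma}$ with a rational $\gamma\in(0,\epsilon/2)$. Then $v\circ\iota^{-1}$ extends to a $C^2$ function at the origin. Treating $|y|\le1$ and $|y|>1$ separately, we see that every finite sum
\[ V(x)=\sum_a v_a(g_a(x)), \]
with such $v_a$ and arbitrary semialgebraic maps $g_a$, is tame. When the $g_a$ are linear projections this is a many-body potential, and $\cT$ is the countable set of eigenvalues of its subsystems. In that case one may also take for $v_a$ any bounded semialgebraic function that tends to zero, with no condition on derivatives. A curved example with countable $\cT\cup\cT_0$ is $v(\dist(x,S))$, where $S$ is a paraboloid or an algebraic curve.

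For these potentials the incompleteness found in \cite{K} cannot be produced by a short range perturbation.

\begin{theorem}\label{wave}
Suppose that $V$ is bounded and semialgebraic with $\cT$ countable, or tame with $\cT\cup\cT_0$ countable. Let $W$ be short range. Then the wave operators
\[ \Omega_\pm=\operatorname*{s-lim}_{t\to\mp\infty}e^{itH_{V+W}}e^{-itH_V}P_{\rm ac}(H_V) \]
exist, and their ranges equal the orthogonal complement of the eigenvectors of $H_{V+W}$.
\end{theorem}

Here is the idea of the proof. We need a vector field that expands all large distances and changes $V$ at a bounded rate. If every relevant quantity $g$ were a monomial in some coordinates, the deformation $g\mapsto g^{1+t}$ would do this. It preserves all multiplicative relations and moves $g$ with velocity $g\log|g|$. The Logarithmic Lemma says that any finite family of semialgebraic functions can be moved in this way, up to errors $O(|g|)$. We apply it to the mutual positions of finitely many points. Then we pass from finite configurations to a function $\Phi$ on $\R^d$, adding one stratum at a time. The gradient of $\Phi$ is tangent to all strata. Its Hessian is about $\log\ell$ in a direction in which the geometry is trivial on the scale $\ell$. Thus $\Phi$ is a curved analog of the convex functions of Graf \cite{Gr} and Yafaev \cite{Ya}. It gives a Mourre estimate. The second commutator is too large for the abstract Mourre theory, but it gains a small power of $\log|x|$, and this turns out to be enough.

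\section{A Logarithmic Lemma}

Throughout the paper $r=|x|$, $\hat x=x/r$, and $0\log0=0$. The letters $C,c$ denote positive constants that do not depend on the points under consideration.

We use the standard properties of semialgebraic sets and maps \cite{BCR,vdD}: elimination of quantifiers, smooth cell decomposition, semialgebraic choice, triangulation, polynomial growth, and the \L ojasiewicz inequality. We also use the following bound \cite{Wo}. If $Z$ runs over a semialgebraic family of subsets of $\R^k$ of dimension less than $k$, then for every ball $B$ of radius $\varrho$
\begin{equation}\label{tube}
|\{u\in B:\dist(u,Z)<s\}|\le Cs\varrho^{k-1}.
\end{equation}

We begin with a gradient bound of a type familiar in Lipschitz stratification theory, see \cite{Pa}.

\begin{lemma}\label{grad}
Let $g$ be a semialgebraic function on an open set $U\subset\R^k$, $k\ge1$. There is a nonempty closed semialgebraic set $Z\supset\partial U$ of dimension less than $k$ such that $g$ is smooth on $U\setminus Z$ and
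\[ |\nabla g(u)|\le C|g(u)|/\dist(u,Z). \]
If $g$ depends semialgebraically on a parameter, then so does $Z$, and $C$ can be chosen uniformly.
\end{lemma}

\begin{proof}
The bound survives an enlargement of $Z$, so we may treat one derivative $\partial_a$ at a time. Choose $Z$ so that on each component of $U\setminus Z$ either $g\equiv0$, or $g$ has no zeros and both $h=\partial_ag/g$ and $\partial_ah$ have constant sign, possibly zero.

In the second case put $\delta=\dist(u,Z)$ and $\lambda(u)=\delta|h(u)|$. Let $q(u)$ be the largest of the four numbers $(g(u\pm\delta e_a/2)/g(u))^{\pm1}$. Since $|h|$ is monotone in the direction $e_a$, we have $q\ge e^{\lambda/2}$. If $\lambda$ were unbounded, then $t\mapsto\inf\{q:\lambda\ge t\}$ would be a finite semialgebraic function of exponential growth, which is impossible. In the presence of a parameter, take the infimum over the parameter too.
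\end{proof}

\begin{lemma}[Logarithmic Lemma]\label{log}
Let $g_1,\dots,g_n$ be smooth semialgebraic functions without zeros on a semialgebraic manifold $M$. There is $C$ such that at every $x\in M$ some $v\in T_xM$ satisfies
\[ \bigl|dg_i(v)-g_i\log|g_i|\bigr|\le C|g_i|,\qquad i=1,\dots,n. \]
\end{lemma}

\begin{proof}
Let $\ell=(\log|g_1|,\dots,\log|g_n|)$. We must bound the distance from $\ell(x)$ to the range of $d\ell_x$. Equivalently, we must bound $\xi\cdot\ell(x)$ on the semialgebraic set
\[ \{(\xi,x)\in\R^n\times M:\ |\xi|=1,\ \xi\cdot d\ell_x=0\}. \]
Decompose this set into cylindrical cells, with $\xi$ as the first variables, and fix one cell. Let $D$ be its projection to the $\xi$ space. Its fibers over $D$ are connected by semialgebraic paths, so $\xi\cdot\ell$ is constant on each fiber. The cell also has a continuous semialgebraic section $s:D\to M$. It therefore suffices to bound $G(\xi)=\xi\cdot\ell(s(\xi))$. Along any semialgebraic path in $D$, $G$ is continuous, and apart from finitely many points
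\begin{equation}\label{env}
\frac{dG}{dt}=\frac{d\xi}{dt}\cdot\ell(s(\xi)).
\end{equation}

By triangulation, $D$ is a finite union of sets $\psi(\Delta)$, where $\Delta$ is an open simplex and $\psi$ is continuous and semialgebraic on $\overline\Delta$. By the \L ojasiewicz inequality, $\psi$ is H\"older continuous with some exponent $\eta>0$, and $|g_i\circ s\circ\psi|^{\pm1}\le C\dist(\cdot,\partial\Delta)^{-C}$. Let $b$ be the barycenter of $\Delta$. For $a\in\Delta$ consider $\xi(t)=\psi(a+t(b-a))$.

On the arc $2^{-l-1}\le t\le2^{-l}$ we have $|\ell(s(\xi))|\le C(l+1)$. The coordinates of $\xi(t)$ have a number of monotonicity intervals bounded independently of $a$. Hence the length of this arc is at most a constant times its diameter, and so at most $C2^{-l\eta}$. By \eqref{env},
\[ |G(\psi(a))-G(\psi(b))|\le C\sum_{l\ge0}(l+1)2^{-l\eta}. \qedhere \]
\end{proof}

\section{An Extension Lemma}

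Fix a bounded semialgebraic map $f=(f_1,\dots,f_n)$ on $\R^d$. A \emph{sheet} of dimension $k$ is a set that, after a permutation of coordinates, is the graph of a smooth semialgebraic map with bounded gradient over an open subset of $\R^k$. Sheets need not be connected. A sheet of dimension zero is a point.

We will partition $\R^d$ into sheets $M_0=\{0\},M_1,\dots,M_m$ of nondecreasing dimension. Only $M_m$ will be open, and $f$ will be smooth on it. Put
\[ Z_j=M_0\cup\dots\cup M_j,\qquad \delta_j(x)=\dist(x,Z_j),\qquad N_j=(d+2)^{m-j}. \]
For $x\in M_j$ with $j<m$, let $K(x)=T_xM_j$. For $x\in M_m$, let $K(x)$ be the set of $v$ with $|df_a(v)|\le|f_a(x)|$ for all $a$.

Part (b) below is a version, for finite sets, of the extension property of Mostowski's Lipschitz stratifications \cite{Mos,Pa}.

\begin{lemma}[Extension Lemma]\label{ext}
The partition can be chosen so that all $Z_j$ are closed and the following holds for $x\in M_j$, $j\ge1$.

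{\rm (a)} If $M_j$ is the graph of $g$ over $U$ and $x=(u,g(u))$, then $B(u,c\delta_{j-1}(x))\subset U$, and $|\nabla^ig(u)|\le C\delta_{j-1}(x)^{1-i}$ for $i=1,2,3$.

{\rm (b)} Let $x_0=x$, $v_0\in T_xM_j$ and $|v_0|\le\delta_{j-1}(x)$. For any points $x_1,\dots,x_{N_j}\notin Z_{j-1}$ there are $v_i\in CK(x_i)$ such that $|v_i-v_l|\le C|x_i-x_l|$ for $0\le i,l\le N_j$.
\end{lemma}

\begin{proof}
We construct closed semialgebraic sets $\R^d=\Sigma_d\supset\dots\supset\Sigma_0\ni0$ with $\dim\Sigma_k\le k$, and split $\Sigma_k\setminus\Sigma_{k-1}$ into sheets of dimension $k$.

Suppose that $\Sigma_k$ has been constructed, $k\ge1$. Every $k$-plane is a graph of uniformly bounded slope over some coordinate plane. So cell decomposition gives a closed set $\Sigma'\subset\Sigma_k$ of smaller dimension, containing $0$, such that $\Sigma_k\setminus\Sigma'$ is a finite disjoint union of sheets whose frontiers lie in $\Sigma'$. For $k=d$ we take one sheet, on which $f$ is smooth. From now on we only delete subsets of smaller dimension from these sheets. Their number is thus fixed, and so are their exponents $m-j$. Let $N$ be the largest of their numbers $N_j$. Note that $K$ is now defined outside $\Sigma'$.

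Fix one of these sheets, parametrized by $x_0(u)=(u,g(u))$, and a coordinate $u_a$. For ${\bf x}=(x_1,\dots,x_N)$ with $x_i\notin\Sigma'$, let $\lambda(u,{\bf x})$ be the infimum of those $\lambda$ for which there are $v_i\in\lambda K(x_i)$ with
\[ |v_i-v_l|\le\lambda|x_i-x_l|\quad(0\le i,l\le N),\qquad x_0=x_0(u),\quad v_0=\partial_ax_0(u). \]
It is finite: take $v_i=v_0$ if $x_i=x_0$, and $v_i=0$ otherwise.

Suppose that ${\bf x}={\bf x}(u)$ is a semialgebraic function of $u$. Apply Lemma~\ref{grad} to the coordinates of $x_i(u)-x_l(u)$ and of $f(x_i(u))$. Enlarge $Z$ so that outside $Z$ each $x_i(u)$ is smooth and locally stays in one sheet. The vectors $v_i=\partial_ax_i(u)$ then show that
\begin{equation}\label{wit}
\lambda(u,{\bf x}(u))\le C/\dist(u,Z).
\end{equation}

Let $\Lambda(u)=\sup_{\bf x}\lambda(u,{\bf x})$. If $\Lambda=\infty$ on a ball, choose ${\bf x}(u,t)$ semialgebraically with $\lambda>t$. Then \eqref{wit} holds with sets $Z_t$ and a uniform constant. By \eqref{tube} the ball contains a point at distance at least $c$ from $Z_t$, which is absurd for large $t$. So $\Lambda$ is finite outside a closed set of smaller dimension. There we choose ${\bf x}(u)$ with $\lambda\ge\Lambda/2$, and \eqref{wit} gives $\Lambda(u)\le C/\dist(u,Z)$.

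Take one set $Z$ that serves for all $a$, and also for Lemma~\ref{grad} applied to the entries of $\nabla g$ and $\nabla^2g$. Do this for every sheet, and add the closures of the sets $x_0(Z\cap U)$ to $\Sigma'$. This gives $\Sigma_{k-1}$. Lifting the segment from $u$ to its nearest point in $Z$, we find $\dist(x_0(u),\Sigma_{k-1})\le C\dist(u,Z)$. Since $Z_{j-1}\supset\Sigma_{k-1}$, part (a) follows. So does (b), after we expand $v_0$ in the basis $\partial_ax_0$.
\end{proof}

Call a finite family of pairs $(x_i,v_i)$ \emph{$C$-logarithmic} if each $v_i$ is tangent to the sheet through $x_i$, and
\begin{gather}
\bigl|df_a(v_i)-f_a\log|f_a|\bigr|\le C|f_a|\quad\text{at } x_i,\text{ for all $a$, if } x_i\in M_m,\label{l1}\\
\bigl|v_i-v_l-(x_i-x_l)\log|x_i-x_l|\bigr|\le C|x_i-x_l|.\label{l2}
\end{gather}
A vector $v$ is \emph{$C$-admissible} at $x\in M_j$ if any $N_j$ points outside $Z_{j-1}$ carry vectors that form a $C$-logarithmic family together with $(x,v)$. We drop $C$ from these terms when it is independent of the points.

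The use of Helly's theorem in the next lemma follows the work on finiteness principles for Lipschitz selection, see \cite{FS}.

\begin{lemma}\label{adm}
{\rm (a)} The zero vector is admissible at the origin.

{\rm (b)} If $v$ is admissible at $x\in M_j$, $j\ge1$, and $v'\in T_xM_j$ is $O(\delta_{j-1}(x))$, then $v+v'$ is admissible.

{\rm (c)} If $w$ is admissible at $y\in Z_{j-1}$ and $x=y+h\in M_j$, then there is an admissible vector $v$ at $x$ with $v=w+h\log|h|+O(|h|)$.
\end{lemma}

\begin{proof}
(a) Partition $(\R^d)^{N_0+1}$ into finitely many manifolds on which each $x_i$ stays in one sheet, and the coordinates of $x_i-x_l$ and $f(x_i)$ are smooth and of constant sign. Apply the Logarithmic Lemma to those coordinates that do not vanish. Since $|h_a\log(|h_a|/|h|)|\le|h|$ for any vector $h$, we obtain a logarithmic family on every configuration. If $x_0=0$, tangency to $M_0$ forces $v_0=0$.

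(b) Add the vectors given by the Extension Lemma to those given by admissibility.

(c) For each $N_j$-tuple outside $Z_{j-1}$, consider the set of $v$ such that $(y,w)$ and $(x,v)$ extend to a $C$-logarithmic family on that tuple. These sets are compact and convex. Any $d+1$ of them intersect, because $w$ is admissible and $(d+1)N_j+1\le N_{j-1}$. By Helly's theorem they have a common point.
\end{proof}

\section{The Construction}

We first attach a model function $\Psi_j$ to each sheet $M_j$, $1\le j<m$. We use the regularization of Lasry and Lions \cite{LL},
\[ D(x)=\sup_y\bigl(\delta_{j-1}(y)^2-2|x-y|^2\bigr). \]
It is semialgebraic, and $\delta_{j-1}^2\le D\le2\delta_{j-1}^2$. The function $D+2|x|^2$ is convex. The function $D-2|x|^2$ is concave, being the supremum over $y$ of the jointly concave function $(\delta_{j-1}(y)^2-|y|^2)-|y-2x|^2$. Hence $|\nabla^2D|\le4$ and $|\nabla D|\le C\delta_{j-1}$.

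Let $M_j$ be the graph of $g$ over $U$. For $x=(u,z)$ with $u\in U$, put $\pi(x)=(u,g(u))$. Let $Q_j(x)$ be the orthogonal projection onto the normal space of $M_j$ at $\pi(x)$, and let $q=|Q_j(x-\pi(x))|^2$. For a small fixed $\epsilon_1>0$ set
\[ O_j=\{x:\ u\in U,\ q<\epsilon_1D\},\qquad \lambda_j=\log(\delta_{j-1}/\delta_j)\ge0. \]
By Lemma~\ref{ext}(a), $\lambda_j$ is bounded outside $O_j$, while in $O_j$
\[ \sqrt q\asymp\delta_j\asymp|x-\pi(x)|\le\tfrac12\delta_{j-1},\qquad |\nabla Q_j|\le C/\delta_{j-1}, \]
\[ |\nabla q|\le C\delta_j,\qquad \nabla^2q=2Q_j+O(\delta_j/\delta_{j-1}). \]
Outside $O_j$ we redefine $Q_j=I$. We write $P_j=I-Q_j$.

Let $\theta(t)$ be $\frac14t\log t$ times a piecewise polynomial $C^2$ cutoff that equals $1$ near $0$ and vanishes for $t\ge\epsilon_1/2$. Put $\Psi_j=D\,\theta(q/D)$ in $O_j$, and $\Psi_j=0$ elsewhere. The bounds above give $|\nabla\Psi_j|\le C\delta_j(1+\lambda_j)$. So $\Psi_j\in C^1(\R^d)$, and $\nabla\Psi_j=0$ on $Z_j$. Off $Z_j$ the gradient is locally Lipschitz, and
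\begin{equation}\label{psi}
\nabla^2\Psi_j=-\lambda_jQ_j+O(1).
\end{equation}

We need one more consequence of the Extension Lemma. Let $1\le i\le l<m$, $y\in M_l$, $x\notin Z_i$ and $|x-y|\le\delta_i(x)$. Then
\begin{equation}\label{angle}
\lambda_i(x)\|Q_l(y)P_i(x)\|\le C.
\end{equation}
Indeed, we may assume that $x\in O_i$. By Lemma~\ref{ext}(b), a vector tangent to $M_i$ at $\pi(x)$, of length $\delta_{i-1}(x)/2$, lies within $C|y-\pi(x)|\le C\delta_i(x)$ of $T_yM_l$. So the norm in \eqref{angle} is at most $Ce^{-\lambda_i(x)}$.

We call a function \emph{definable} if it is definable in the real field with exponentiation. This structure is o-minimal by Wilkie's theorem \cite{Wi}. Hence cell decomposition, definable choice and uniform bounds on the number of monotonicity intervals remain valid in it \cite{vdD}.

\begin{theorem}\label{constr}
There is a definable function $\Phi\in C^1(\R^d)$ such that $\nabla\Phi(x)$ is admissible at every $x$, and $\Phi-\frac12r^2\log r-\sum_{j=1}^{m-1}\Psi_j$ has a globally Lipschitz gradient.
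\end{theorem}

\begin{proof}
We construct $\Phi_0,\dots,\Phi_{m-1}$ so that $\nabla\Phi_j$ is admissible on $Z_j$, and $\Phi_j-\frac12r^2\log r-\sum_{1\le i\le j}\Psi_i$ has a Lipschitz gradient. By Lemma~\ref{adm}(a) we can take $\Phi_0=\frac12r^2\log r$.

Suppose that $\Phi_{j-1}$ is given, $1\le j\le m$, and let $X=\nabla\Phi_{j-1}$. By \eqref{psi}, near each $x\notin Z_{j-1}$ the map $X$ differs by a $C$-Lipschitz map from the linear map
\begin{equation}\label{Aj}
A_{j-1}(x)=\log\delta_{j-1}(x)+\sum_{1\le i<j}\lambda_i(x)P_i(x).
\end{equation}

1. Let $x\in M_j$, let $y\in M_l$ be a nearest point of $Z_{j-1}$, and put $h=x-y$. Then $h$ is normal to $M_l$, and $\delta_{j-1}(y+th)=t|h|$ for $0<t\le1$. At these points $\lambda_i=0$ for $l<i<j$. For $i\le l$ we have $\lambda_i|P_ih|\le C|h|$ by \eqref{angle}. Integrating \eqref{Aj} along the segment gives
\[ X(x)=X(y)+h\log|h|+O(|h|). \]
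By Lemma~\ref{adm}(c), $X(x)$ lies within $C\delta_{j-1}(x)$ of an admissible vector. Hence its normal component $\nu(x)$ is $O(\delta_{j-1}(x))$. Its tangential component is admissible by Lemma~\ref{adm}(b). If $j=m$, there is no normal component, and the theorem follows with $\Phi=\Phi_{m-1}$.

2. Let $j<m$. We show that $\nu$ has a bounded pointwise Lipschitz constant on $M_j$. Let $x'=x+h\in M_j$ tend to $x$. Write $Q,Q'$ for the normal projections at $x,x'$, and $P=I-Q$. Then
\[ \nu(x')-\nu(x)=Q'(X(x')-X(x))+Q'PX(x)+(Q'-Q)\nu(x). \]
The last term is $O(|h|)$. Both $Qh$ and $Q'h$ are $O(|h|^2/\delta_{j-1}(x))$. The first term is $QA_{j-1}(x)h+O(|h|)$, which is $O(|h|)$ by \eqref{angle} with $y=x$. Since $PX(x)$ is admissible, \eqref{l2} for the test point $x'$ shows that the middle term is $-Q'h\log|h|+O(|h|)=O(|h|)$. As $h\to0$, all these constants are independent of $x$.

3. Extend $\nu$ by zero on $Z_{j-1}$. We claim that for all $x,x'\in Z_j$
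\begin{equation}\label{whit}
|\nu(x)-\nu(x')|\le C|x-x'|,\qquad |\nu(x)\cdot(x'-x)|\le C|x-x'|^2.
\end{equation}
If $|x-x'|\ge c\delta_{j-1}(x)$, this follows from $|\nu|\le C\delta_{j-1}$. Otherwise both points lie in $M_j$ and are joined by a path in $M_j$ of length at most $C|x-x'|$. Then we use step 2 and Lemma~\ref{ext}(a).

Inequalities \eqref{whit} are Whitney's conditions for a function $\Xi$ with Lipschitz gradient such that $\Xi=0$ and $\nabla\Xi=-\nu$ on $Z_j$. By a theorem of Azagra, Le Gruyer and Mudarra \cite{ALM}, for a large constant $C_1$ one can take $\Xi+C_1|x|^2$ to be the convex envelope of
\[ C_1|x|^2+\inf_{y\in Z_j}\bigl(-\nu(y)\cdot(x-y)+C_1|x-y|^2\bigr). \]
By Carath\'eodory's theorem this $\Xi$ is definable. Put $\Phi_j=\Phi_{j-1}+\Xi+\Psi_j$. Its gradient equals $X$ on $Z_{j-1}$ and the tangential component of $X$ on $M_j$. This completes the induction.
\end{proof}

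Let us collect the properties of $\Phi$. Write $\delta=\delta_{m-1}$ for the distance to the complement of the open sheet, and $\log_-\delta=\max(0,-\log\delta)$. By \eqref{tube}, $\log_-\delta$ is uniformly locally in $L^p$ for every $p<\infty$. For $r\ge4$,
\begin{equation}\label{size}
\Phi=\tfrac12r^2\log r+O(r^2),\qquad \nabla\Phi=x\log r+O(r),
\end{equation}
\begin{equation}\label{hess}
\nabla^2\Phi=A+O(1),\qquad A=\log r-\sum_j\lambda_jQ_j=\log\delta+\sum_j\lambda_jP_j.
\end{equation}
This is also the distributional Hessian, since $\nabla\Phi$ is continuous and almost every line meets $Z_{m-1}$ in a finite set.

Tangency of $\nabla\Phi$ at $\pi(x)$ and \eqref{size} give $|Q_j\hat x|\le C(\delta_j/r+1/\log r)$ in $O_j$. Since $\lambda_j\le\log(r/\delta_j)$, it follows that
\begin{equation}\label{col}
A\hat x=\hat x\log r+O(1+\log_-\delta).
\end{equation}

Finally, on a distant ball $B(x_0,\varrho)$ of fixed radius there is a constant matrix $A_0=O(\log|x_0|)$ with
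\begin{equation}\label{bmo}
|\nabla^2\Phi-A_0|\le C(1+\log_-\delta).
\end{equation}
Indeed, on this ball $\lambda_j=\log t_j+O(1+\log_-\delta)$, where $t_j=(1+\delta_{j-1}(x_0))/(1+\delta_j(x_0))$. If $t_j$ is large, the ball lies in $O_j$, and $Q_j$ varies on it by $O(1/t_j)$.

\section{A Smoothing Lemma}

We first show that definable functions are nearly invariant under radial shifts.

We recall two facts on functions of bounded variation \cite[Section 3.7]{AFP}. The gradient measure gives no mass to manifolds of dimension at most $d-2$, and its restriction to a $C^1$ hypersurface is normal to it. A definable function has a bounded number of monotonicity intervals on each line. So its variation on a ball of fixed radius is at most a constant times its oscillation there.

\begin{lemma}\label{rad}
Let $g$ be definable and $\varrho>0$. Let $R=|x_0|$ be large, $e=x_0/R$ and $|s|\le1$. If $g_I$ is the truncation of $g$ to an interval $I\subset[-\sqrt R,\sqrt R]$, then
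\[ \int_{B(x_0,\varrho)}|g_I(x+se)-g_I(x)|\,dx\le C(1+|I|)/\log R. \]
\end{lemma}

\begin{proof}
We may assume that $|g|\le2\sqrt r$. Partition $\R^d$ into finitely many $C^1$ cells on which $g$ is $C^1$. Let $\eta(x)$ be the distance from $(\hat x,0)$ to the tangent space, at $(x,g(x))$, of the graph of $g$ over the cell of $x$. Put $\bar\eta(r)=\sup_{|x|=r}\eta(x)$, and choose a definable curve $r\omega(r)$, $|\omega|=1$, on which $\eta\ge\bar\eta/2$. For large $r$ it is $C^1$ and lies in one cell. Its tangent vector shows that
\[ \tfrac12\bar\eta(r)\le r|\omega'(r)|+\Bigl|\frac d{dr}g(r\omega(r))\Bigr|. \]
The coordinates of $\omega$ and the function $g(r\omega(r))$ are eventually monotone. Hence $\int^\infty\bar\eta\,dr/r<\infty$. Since $\bar\eta$ is eventually monotone as well, $\bar\eta\le C/\log r$.

On open cells we get $|\hat x\cdot\nabla g|\le\bar\eta(1+|\nabla g|)$. On cells of dimension $d-1$ the normal component of $\hat x$ is at most $\bar\eta$. So on $B(x_0,\varrho+1)$ we have the inequality of measures
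\[ |\partial_eg_I|\le C(\log R)^{-1}(dx+|\nabla g_I|). \]
The mass of $|\nabla g_I|$ on this ball is at most $C|I|$, and the lemma follows.
\end{proof}

From now on $V=F\circ f$ is tame, $W$ is short range, $H=H_{V+W}$, and $\Phi$ is constructed from $f$. Since $\nabla\Phi$ is tangent to all sheets, the measure $\nabla\Phi\cdot\nabla V$ has no singular part. By \eqref{l1} it is a bounded function.

Fix an even, nonnegative $\phi\in C_0^\infty(B(0,1))$ with integral one. Put $\Pi=I-\hat x\otimes\hat x$ and
\[ \tilde\Phi=\Phi*\phi,\qquad X=\nabla\tilde\Phi,\qquad \cA=\nabla^2\tilde\Phi,\qquad Y=X-\nabla\Phi, \]
\[ \cV=X\cdot\nabla(V+W)+\tfrac12\Delta^2\tilde\Phi. \]
For any constant $E$, the distribution $\cV$ can be written as
\begin{equation}\label{vir}
\begin{split}
\cV={}&\nabla\Phi\cdot\nabla V-(V-E)\dv Y-W\dv X\\
&+\dv\bigl((V-E)Y+WX+\tfrac12\nabla\Delta\tilde\Phi\bigr).
\end{split}
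\end{equation}

\begin{lemma}[Smoothing Lemma]\label{smooth}
{\rm (a)} The function $\tilde\Phi$ satisfies \eqref{size}. All derivatives of $\cA$ of positive order are bounded, and for large $r$
\[ -C\le\cA\le\log r+C,\qquad \cA=\Pi\cA\Pi+\log r\,\hat x\otimes\hat x+O(1). \]

{\rm (b)} The field $Y$ is bounded, $\nabla Y$ is uniformly locally in every $L^p$, $p<\infty$, and $\cV$ is a bounded form on $H^1$.

{\rm (c)} There is $\kappa\in(0,1)$ such that for large $R=|x_0|$ and $e=x_0/R$, we have $|\partial_e\cA|\le C(\log R)^{-\kappa}$ on $B(x_0,1)$. For $u,u'$ supported in this ball,
\[ |\la u,(\partial_e\cV)u'\ra|\le C(\log R)^{-\kappa}\|u\|_{H^2}\|u'\|_{H^2}. \]
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{size}--\eqref{bmo}.

Fix $p>\max(d,2)$. Convolution with $\phi$ preserves affine maps. So by Morrey's inequality, for any vector field $Z$ and any constant matrix $A_0$,
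\begin{equation}\label{mor}
|(Z*\phi-Z)(x)|\le C\|\nabla Z-A_0\|_{L^p(B(x,1))}.
\end{equation}
With \eqref{bmo} this gives the bounds on $Y$. Thus \eqref{vir} has the form $\cV=a_0+\dv a_1$ with $a_0,a_1$ uniformly locally in $L^p$. On a unit ball, Sobolev imbedding gives
\begin{equation}\label{prod}
\|\bar uu'\|_{W^{k,p'}}\le C\|u\|_{H^k}\|u'\|_{H^k},\qquad k=1,2.
\end{equation}
The case $k=1$ proves (b).

Call a function $a$ \emph{slow} if for every $q<\infty$ and $\varrho$ there is $\kappa>0$ such that
\[ \|a(\cdot+se)-a\|_{L^q(B(x_0,\varrho))}\le C(\log R)^{-\kappa},\qquad |s|\le1. \]
If these differences are bounded in every $L^q$, it suffices to check $q=1$. By Lemma~\ref{rad}, bounded definable functions are slow. So $f$ and $df(\nabla\Phi)$ are slow. As $F\in C^2$, so are $V$ and $\nabla\Phi\cdot\nabla V$.

For an entry of $\nabla^2\Phi$, apply Lemma~\ref{rad} with an interval of length $(\log R)^{1/2}$ centered at the corresponding entry of $A_0$. By \eqref{bmo}, truncation changes the entry by $O((\log R)^{-1/2})$ in $L^1$. So $\nabla^2\Phi$ is slow. Consequently $\nabla Y$ and $\nabla\Delta\tilde\Phi$ are slow, and so is $Y$ by \eqref{mor}. The terms containing $W$ decay like a power of $r$. Hence $a_0$ and $a_1$ are slow.

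The identity
\[ \partial_ea=\bigl(a(\cdot+e)-a\bigr)+\partial_e\int_0^1\bigl(a-a(\cdot+se)\bigr)\,ds \]
shows that for slow $a$ the local $W^{-1,p}$ norm of $\partial_ea$ is $O((\log R)^{-\kappa})$. For $a=\nabla^2\Phi$ this gives the bound on $\partial_e\cA$. For $a=a_0,a_1$, together with \eqref{prod} for $k=2$, it gives the bound on $\partial_e\cV$.
\end{proof}

\section{A Mourre Estimate}

We consider energies $E$ that satisfy, for some $\gamma>0$,
\begin{equation}\label{hyp}
E\notin\cT,\qquad \nabla\Phi\cdot\nabla V\le-\gamma\ \text{ wherever }|V-E|\le\gamma\text{ and }\delta\ge1/\gamma.
\end{equation}
Let $\cK$ be a symmetric matrix function with $\cK=\Pi\cA\Pi+O(1)$, and put
\[ \mathcal Q(u)=2\la\nabla u,\cK\nabla u\ra-\la u,\cV u\ra. \]
The proof below uses limit operators, as in the theory of the essential spectrum \cite{LS}.

\begin{proposition}\label{mourre}
If \eqref{hyp} holds, there are $C$ and $R_0$ such that for $u\in C_0^\infty(\{r>R_0\})$
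\[ \mathcal Q(u)\ge\frac\gamma2\|u\|^2-C\|\partial_ru\|^2-C\|(H-E)u\|_{H^{-1}}^2. \]
\end{proposition}

\begin{proof}
Otherwise there are normalized $u_n$ that violate the inequality with $C=R_0=n$. Write $(H-E)u_n=h_n+\dv h_n'$, where $\|h_n\|^2+\|h_n'\|^2$ is the squared $H^{-1}$ norm. Let $\cA_+=\cA+C\ge0$. We have
\[ \mathcal Q(u)\ge2\|\cA_+^{1/2}\Pi\nabla u\|^2-C\|u\|_{H^1}^2,\qquad \|u\|_{H^1}\le C\|u\|+\|(H-E)u\|_{H^{-1}}. \]
Therefore the functions
\[ e_n=|u_n|^2+|\nabla u_n|^2+|\cA_+^{1/2}\Pi\nabla u_n|^2+n\bigl(|\partial_ru_n|^2+|h_n|^2+|h_n'|^2\bigr) \]
have bounded integrals.

1. We claim that for $1\le j<m$, any fixed $\varrho$ and any $\ell_n\to\infty$,
\begin{equation}\label{claim}
\int_{\{\delta_j\le\varrho,\ \delta_{j-1}\ge\ell_n\}}|u_n|^2\to0.
\end{equation}
If $k=\dim M_j$ is zero, the region is eventually empty. Suppose that $k\ge1$ and that the integrals stay above a positive constant along a subsequence. For $x$ in $S_n=M_j\cap\{\delta_{j-1}\ge\ell_n/2\}$ put
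\[ \sigma_x(z)=e^{-|P_j(x)(z-x)|}\,{\bf 1}(|z-x|\le\ell_n^{1/3}). \]
By Lemma~\ref{ext}(a), within distance $2\ell_n^{1/3}$ of a point of $S_n$ the sheet is a single graph, on which $P_j$ varies by $O(\ell_n^{-2/3})$. Hence $\int_{S_n}\sigma_x(z)\,dS(x)\le C$ for all $z$, where $dS$ is surface measure. On the other hand, if $z$ lies in the region in \eqref{claim}, then $S_n\cap B(z,\varrho+1)$ has measure at least $c$. By Fubini's theorem there are $x_n\in S_n$ with
\begin{equation}\label{pick}
\int\sigma_{x_n}e_n<C\int_{B(x_n,\varrho+1)}|u_n|^2.
\end{equation}

Pass to a subsequence along which $\hat x_n\to\omega$, $T_{x_n}M_j\to T$, and $V(x_n+\cdot)\to U$ in $L^1_{\rm loc}$. The last is possible because $V$ has uniformly bounded local variation.

We check that $U$ is constant along $T$. Let $t$ be a unit vector tangent to $M_j$ at $x_n$. Apply Lemma~\ref{ext}(b) to the vector $\ell_nt/2$ and one test point in a ball of fixed radius about $x_n$. In this ball we get $|\partial_tV|\le C(1+|\nabla V|)/\ell_n$ on $M_m$, and the component of $t$ normal to any other sheet is $O(1/\ell_n)$. So the measure $\partial_tV$ has mass $O(1/\ell_n)$ on the ball, which proves the invariance.

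Let $v_n$ be $u_n(x_n+\cdot)$, normalized in $L^2(B(0,\varrho+1))$. By \eqref{pick} a subsequence converges weakly in $H^1_{\rm loc}$ to some $v\ne0$, and
\[ (-\Delta+U-E)v=0,\qquad \omega\cdot\nabla v=0,\qquad \int e^{-|P_Tz|}|v(z)|^2dz<\infty. \]
On balls of fixed radius about $x_n$ we have $\lambda_j\to\infty$ and $P_j\to P_T$ uniformly. By \eqref{hess}, for every $N$ we eventually have $\cA\ge NP_T-C$ there. So \eqref{pick} also gives $P_T(I-\omega\otimes\omega)\nabla v=0$, and hence $P_T\nabla v=0$. Thus $v$ is an eigenfunction of $-\Delta+U$ in $L^2(T^\perp)$, and $E\in\cT$. This contradiction proves \eqref{claim}.

2. Start with $\ell_n^{(0)}=n$. For $j=1,\dots,m-1$ in turn, choose $\ell_n^{(j)}\to\infty$ so slowly that the mass of $u_n$ in $\{\delta_j\le\ell_n^{(j)},\ \delta_{j-1}\ge\ell_n^{(j-1)}\}$ tends to zero. Put $\ell_n=\ell_n^{(m-1)}$. These regions cover $\{\delta\le\ell_n,\ r>n\}$, so the mass of $u_n$ in $\{\delta\le\ell_n\}$ tends to zero.

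Let $\vartheta_n$ be a cutoff that vanishes for $\delta\le\ell_n/2$, equals $1$ for $\delta\ge\ell_n$, and has gradient $O(1/\ell_n)$. Pairing $(H-E)u_n$ with $(1-\vartheta_n)u_n$ shows that $\nabla u_n\to0$ in $L^2(\{\delta\le\ell_n/2\})$. On the complement $\cA\ge\log\ell_n-C$, so the bound on $e_n$ gives the same conclusion there. Thus $\|\nabla u_n\|\to0$.

Lemma~\ref{ext}(b) with $j=m$ gives $|\nabla V|\le C/\delta$. So we may also pair $(H-E)u_n$ with $\vartheta_n(V-E)u_n$, and we obtain $\|(V-E)u_n\|\to0$.

3. Now use \eqref{vir}. The divergence term contributes $O(\|\nabla u_n\|)$. The term $(V-E)\dv Y$ contributes at most $C\|(V-E)u_n\|\,\|u_n\|_{H^1}$, and $W\dv X$ tends to zero at infinity. By step 2 and \eqref{hyp}, $\limsup\la u_n,\cV u_n\ra\le-\gamma$. Since $\cK\ge-C$, we get $\liminf\mathcal Q(u_n)\ge\gamma$, a contradiction.
\end{proof}

\section{Singular Continuous Spectrum}

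We now turn Proposition~\ref{mourre} into a resolvent bound. As in \cite{Va,AIIS}, we commute $H$ with a function of the radial momentum.

For large $r$ define $\rho$ by $\tilde\Phi=\frac12\rho^2\log\rho$, and extend it to a smooth function $\rho\ge3$ on $\R^d$. Write $L=\log\rho$. By Lemma~\ref{smooth}(a),
\[ \rho=r(1+O(1/L)),\qquad \nabla\rho=\frac{X}{\rho(L+1/2)}=\hat x+O(1/L) \]
for large $r$, and all higher derivatives of $\rho$ are $O(1/\rho)$. Put $\beta=\kappa/5$ and
\[ \omega_j=\rho^{-1}L^{-1-j\beta},\qquad b=\epsilon_0L^\beta\nabla\rho,\qquad B=-i\bigl(b\cdot\nabla+\tfrac12\dv b\bigr). \]
The derivatives of $b$ are bounded. So the unitary group $e^{isB}$, given by the flow of $b$, is exponentially bounded on Sobolev spaces with weights $\rho^aL^{a'}$. We choose $\epsilon_0$ so small that its norm is at most $Ce^{|s|/4}$ on each of the finitely many such spaces used below.

For large $r$ we have $b=\mu X$ with $\mu\asymp\omega_{-1}$. Moreover $\nabla b=\mu\cK$, where
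\[ \cK=\cA+\mu^{-1}X\otimes\nabla\mu=\Pi\cA\Pi+O(1). \]
We use this $\cK$ in Proposition~\ref{mourre}. The commutator $\cC=i[H,B]$ is, for large $r$,
\begin{equation}\label{comm}
\cC=-2\dv(\mu\cK\nabla)-\mu\cV+\mathcal R,
\end{equation}
where $\mathcal R$ and $\nabla\mathcal R$ are $O(\rho^{-2}L^2)$.

Consider $[\cC,B]$. Up to terms of size $\rho^{-2}L^C$, it consists of the forms obtained when $b\cdot\nabla$ falls on $\cA$ or on $\cV$ in \eqref{comm}. On $B(x_0,1)$ we have $b=\epsilon_0L(x_0)^\beta(\hat x_0+O(1/L))$ in $C^2$. Part (c) of the Smoothing Lemma controls the derivative along $\hat x_0$, and parts (a) and (b) control the remainder. Since $\mu L^{\beta-\kappa}\asymp\omega_3$, we obtain
\begin{equation}\label{double}
|\la u,[\cC,B]u'\ra|\le C\|\omega_3^{1/2}u\|_{H^2}\|\omega_3^{1/2}u'\|_{H^2}.
\end{equation}

Write $\|u\|_s=\|\la x\ra^su\|$.

\begin{lemma}\label{key}
Assume \eqref{hyp}, and let $1/2<s\le3/4$. For all large $R$, all complex $z$ close to $E$, and all $u\in H^2$, we have, with $\psi=(H-z)u$,
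\[ \int_{\rho\ge2R}\omega_2|u|^2\le C\|\psi\|_s\|u\|_{-s}+C\|\psi\|^2+C\int_{\rho\ge R/8}\rho^{-3/2}|u|^2. \]
The constant does not depend on $R$, $z$ or $u$.
\end{lemma}

\begin{proof}
Let $\chi(t)=\int_0^t(1+\tau^2)^{-2}d\tau$. Take a smooth nondecreasing $\vartheta$ that vanishes on $(-\infty,1]$, equals $1$ on $[2,\infty)$, and has $\sqrt{\vartheta\vartheta'}$ smooth. Put
\[ \zeta=\vartheta(\rho/R)\exp(-L^{-\beta}),\qquad G=\zeta\chi(B)\zeta. \]
Assume first that $u\in C_0^\infty$. Set $v=\zeta u$, $y=(B+i)^{-2}v$, and
\[ \cE=\|\omega_3^{1/2}v\|_{H^2}^2+\|\rho^{-3/4}u\|_{H^2}^2+\|\zeta\psi\|^2. \]
We estimate functions of $B$, and their commutators, through
\[ (B\pm i)^{-2}=-\int_0^\infty te^{-t}e^{\pm itB}dt, \]
\[ [S,\chi(B)]=\int_\R\frac{1+|t|}4e^{-|t|}\int_0^1e^{i\tau tB}[S,B]e^{i(1-\tau)tB}d\tau\,dt. \]
By the choice of $\epsilon_0$ these integrals converge in our weighted spaces. In particular $\|\omega_3^{1/2}y\|_{H^2}^2\le C\cE$, so terms in $y$ supported in a fixed compact set are $O(\cE)$.

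1. By \eqref{double}, moving $e^{itB}$ past $\cC$ costs $O(|t|e^{|t|/4}\cE)$. Since $\chi'(B)=(B-i)^{-2}(B+i)^{-2}$, the two formulas give
\[ \la v,i[H,\chi(B)]v\ra=\la y,\cC y\ra+O(\cE). \]
Let $w=\mu^{1/2}\zeta_0y$, where $\zeta_0$ is a fixed cutoff, equal to $1$ near infinity and supported where \eqref{comm} and Proposition~\ref{mourre} hold. Then $\la y,\cC y\ra=\mathcal Q(w)+O(\cE)$. The proposition applies to $w$ by density. For $z$ close to $E$ it gives
\[ \mathcal Q(w)\ge\frac\gamma4\|w\|^2-C\|\partial_rw\|^2-C\|(H-z)w\|_{H^{-1}}^2. \]

The last term is $O(\cE)$. Indeed, $(H-z)w$ equals $\mu^{1/2}\zeta_0(B+i)^{-2}\zeta\psi$ plus commutators of $H$ with $\zeta$, $(B+i)^{-2}$ and $\mu^{1/2}\zeta_0$. Each of these commutators maps $\rho^{3/4}H^1$ boundedly to $H^{-1}$.

Next, $\partial_r=i\epsilon_0^{-1}L^{-\beta}B+O(1/L)\nabla+O(1/\rho)$. So $\|\partial_rw\|^2\le C\|\omega_1^{1/2}By\|^2+C\cE$. Integrating by parts and using $\omega_1^2=\omega_{-1}\omega_3$, we find
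\[ \|\omega_1^{1/2}By\|^2\le\|\omega_{-1}^{1/2}y\|\,\|\omega_3^{1/2}B^2y\|+C\cE\le C\|\omega_{-1}^{1/2}y\|\cE^{1/2}+C\cE. \]
Here we used that $B^2(B+i)^{-2}$ is bounded on weighted $L^2$. Altogether,
\begin{equation}\label{s1}
\la v,i[H,\chi(B)]v\ra\ge c\|\omega_{-1}^{1/2}y\|^2-C\cE.
\end{equation}

2. The rest of $\la u,i[H,G]u\ra$ is $2\Re\la i[H,\zeta]u,\chi(B)\zeta u\ra$. We have $i[H,\zeta]=kB+Bk$ with $k=\epsilon_0^{-1}L^{-\beta}\,d\zeta/d\rho$. Write
\[ k\zeta=h_1^2+h_2^2,\qquad h_2^2=\beta\epsilon_0^{-1}\omega_2\zeta^2, \]
where $h_1^2$ is the term containing $\vartheta\vartheta'$. Uniformly in $R$, $h_i=O(\rho^{-1/2})$ and $\nabla h_i=O(\rho^{-3/2})$.

Let $\varphi(t)=t\chi(t)$. For a function $h$,
\[ [\varphi(B),h]=[\chi(B),h]B+\chi(B)[B,h],\qquad [B,h]=-ib\cdot\nabla h. \]
So commuting $k$, $\zeta$ or $h_i$ with these functions of $B$ gains a factor $\rho^{-1}L^C$. The expression under consideration therefore equals
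\[ 4\la h_1u,\varphi(B)h_1u\ra+4\la h_2u,\varphi(B)h_2u\ra+O(\cE). \]
Since $\varphi(t)\ge c(1-(1+t^2)^{-2})\ge0$, this is at least
\[ c\|\omega_2^{1/2}v\|^2-C\|\omega_2^{1/2}y\|^2-C\cE. \]
As $\omega_2=o(\omega_{-1})$, the middle term is absorbed by \eqref{s1}. Thus
\[ \la u,i[H,G]u\ra\ge c\|\omega_2^{1/2}v\|^2-C\cE. \]

3. By elliptic regularity, the $H^2$ norm in the first term of $\cE$ can be replaced by the $L^2$ norm, at the cost of the other two terms. On the support of $v$ we have $\omega_3\le(\log R)^{-\beta}\omega_2$. So for large $R$
\[ \|\omega_2^{1/2}\zeta u\|^2\le C|\Im\la Hu,Gu\ra|+C\|\zeta\psi\|^2+C\|\rho^{-3/4}u\|_{H^2}^2. \]
This extends to all $u\in H^2$. Only the last term changes when $u$ is replaced by $\vartheta(4\rho/R)u$. After that replacement, elliptic regularity bounds it by the last two terms in the lemma.

Finally, $G$ is symmetric and uniformly bounded in the norms $\|\cdot\|$ and $\|\cdot\|_{-s}$, and $|\Im z|\,\|u\|^2\le|\la\psi,u\ra|$. Hence $|\Im\la Hu,Gu\ra|\le C\|\psi\|_s\|u\|_{-s}$.
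\end{proof}

\begin{theorem}\label{reg}
If $E$ satisfies \eqref{hyp} and is not an eigenvalue of $H$, then $E$ is regular.
\end{theorem}

\begin{proof}
It suffices to treat $1/2<s\le3/4$. If \eqref{lap} fails, there are $z_n\to E$ and $u_n\in H^2$ with $\|u_n\|_{-s}=1$ and $\|(H-z_n)u_n\|_s\to0$. By Lemma~\ref{key}, $\int\omega_2|u_n|^2$ is bounded. Since $\rho^{-2s}=o(\omega_2)$, local compactness gives a subsequence that converges in $\|\cdot\|_{-s}$ to a solution $u\ne0$ of $(H-E)u=0$.

Let $J(R)=\int_{\rho\ge R}\omega_2|u|^2$. Passing to the limit in Lemma~\ref{key}, we get $J(2R)\le CR^{-1/4}J(R/8)$ for all large $R$. So $J$ decays faster than any power of $R$. Then $u\in L^2$ and $E$ is an eigenvalue, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For (ii), recall that $|\nabla V|\le C/\delta$. If $\delta(x_n)\to\infty$ and $V(x_n)\to E$, then $E\in\cT_0$. So for $E\notin\cT\cup\cT_0$ and small $\gamma$, the region in \eqref{hyp} is empty, and Theorem~\ref{reg} applies.

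For (i), fix $a\in\R$ and carry out the construction with $f=V-a$. By \eqref{l1},
\[ \nabla\Phi\cdot\nabla V\le(V-a)\bigl(\log(V-a)+C_a\bigr)\qquad\text{where }V>a. \]
Hence \eqref{hyp} holds for every $E\notin\cT$ in the interval $I_a=(a,a+e^{-C_a})$. Let $\mathcal N$ be the complement of $\bigcup_aI_a$. The intervals $I_a$ with $a\in\mathcal N$ are pairwise disjoint, so $\mathcal N$ is countable. By Theorem~\ref{reg}, every energy outside $\cT\cup\mathcal N$ that is not one of the countably many eigenvalues is regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{slow}]
All limits of translates of $V$ are constant, so $\cT$ is empty. The set where the bound in \eqref{lap} fails for $s=1$ is closed, and by Theorem~\ref{main}(i) it is countable. The spectrum is purely absolutely continuous on its complement.

There are arbitrarily large balls on which $V+W$ is arbitrarily close to $\liminf V$. Hence the essential spectrum is $[\liminf V,\infty)$, and this half-line is the absolutely continuous spectrum.
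\end{proof}

\section{Asymptotic Completeness of Wave Operators}

\begin{proof}[Proof of Theorem~\ref{wave}]
Choose $s>1/2$ with $|W|\le C\la x\ra^{-2s}$. By Theorem~\ref{main}, the bound in \eqref{lap} with this $s$ holds for both $H_V$ and $H_{V+W}$ outside a closed countable set. So $|W|^{1/2}$ is Kato smooth for both operators on every compact interval disjoint from that set. By the theory of local smoothness \cite[Theorems XIII.30 and XIII.31]{RS}, the wave operators exist in both directions on the spectral subspaces of such intervals. These subspaces span the orthogonal complement of the eigenvectors, since the exceptional set is countable.
\end{proof}

\section{Discussion}

We have not proved that every bounded semialgebraic potential has empty singular continuous spectrum. If the profile of a layer depends on the direction at infinity, its transverse eigenvalues can fill intervals, and Theorem~\ref{main} says nothing there. The constant limits $\cT_0$ also fill intervals in general. We could remove them because $V-a$ is itself semialgebraic, so that the Logarithmic Lemma applies to it. Transverse eigenvalues are transcendental functions of the profile. To remove them, one would need to know that they have only countably many critical values. The most difficult case appears to be an eigenvalue that lies at a threshold of the transverse operator, where no Fredholm theory is available.

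A second question is to classify the scattering channels of $H_V$ itself. Theorem~\ref{wave} reduces the dynamics of a short range perturbation to that of $H_V$, but does not describe the latter. Curved tubes and cusps can support channels that have no counterpart in the many-body problem, and the function $\Phi$ may be useful in separating them.

\begin{thebibliography}{99}

\bibitem{AIIS} T.~Adachi, K.~Itakura, K.~Ito and E.~Skibsted, \emph{New methods in spectral theory of $N$-body Schr\"odinger operators}, arXiv:1804.07874.

\bibitem{Ag} S.~Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) {\bf 2} (1975), 151--218.

\bibitem{ACH} S.~Agmon, J.~Cruz-Sampedro and I.~Herbst, \emph{Generalized Fourier transform for Schr\"odinger operators with potentials of order zero}, J. Funct. Anal. {\bf 167} (1999), 345--369.

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

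\bibitem{ALM} D.~Azagra, E.~Le Gruyer and C.~Mudarra, \emph{Explicit formulas for $C^{1,1}$ and $C^{1,\omega}_{\rm conv}$ extensions of $1$-jets in Hilbert and superreflexive spaces}, J. Funct. Anal. {\bf 274} (2018), 3003--3032.

\bibitem{BY} S.~Becker and M.~Yang, \emph{Lenses make many points: Pure point spectrum disproves Simon's $L^2$ conjecture}, arXiv:2610.31637.

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{vdD} L.~van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.

\bibitem{Ei} D.~Eidus, \emph{The limiting absorption and amplitude principles for the diffraction problem with two unbounded media}, Comm. Math. Phys. {\bf 107} (1986), 29--38.

\bibitem{EMQV} C.~L.~Epstein, R.~Mazzeo, S.~Quinn and A.~Vasy, \emph{Radiation conditions and uniqueness theorems for open wave-guide networks}, arXiv:2610.20891.

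\bibitem{FS} C.~Fefferman and P.~Shvartsman, \emph{Sharp finiteness principles for Lipschitz selections}, Geom. Funct. Anal. {\bf 28} (2018), 1641--1705.

\bibitem{Gr} G.~M.~Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. {\bf 132} (1990), 73--101.

\bibitem{HMV} A.~Hassell, R.~Melrose and A.~Vasy, \emph{Spectral and scattering theory for symbolic potentials of order zero}, Adv. Math. {\bf 181} (2004), 1--87.

\bibitem{He} I.~Herbst, \emph{Spectral and scattering theory for Schr\"odinger operators with potentials independent of $|x|$}, Amer. J. Math. {\bf 113} (1991), 509--565.

\bibitem{JS} W.~J\"ager and Y.~Sait\=o, \emph{The reduced wave equation in layered materials}, Osaka J. Math. {\bf 34} (1997), 267--301.

\bibitem{K} A.~Kiselev, \emph{Imbedded singular continuous spectrum for Schr\"odinger operators}, J. Amer. Math. Soc. {\bf 18} (2005), 571--603.

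\bibitem{LL} J.-M.~Lasry and P.-L.~Lions, \emph{A remark on regularization in Hilbert spaces}, Israel J. Math. {\bf 55} (1986), 257--266.

\bibitem{LS} Y.~Last and B.~Simon, \emph{The essential spectrum of Schr\"odinger, Jacobi, and CMV operators}, J. Anal. Math. {\bf 98} (2006), 183--220.

\bibitem{La} R.~Lavine, \emph{Absolute continuity of positive spectrum for Schr\"odinger operators with long-range potentials}, J. Funct. Anal. {\bf 12} (1973), 30--54.

\bibitem{Mos} T.~Mostowski, \emph{Lipschitz equisingularity}, Dissertationes Math. {\bf 243} (1985).

\bibitem{Mou} E.~Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. {\bf 78} (1981), 391--408.

\bibitem{Pa} A.~Parusi\'nski, \emph{Lipschitz stratification of subanalytic sets}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 27} (1994), 661--696.

\bibitem{PSS} P.~Perry, I.~M.~Sigal and B.~Simon, \emph{Spectral analysis of $N$-body Schr\"odinger operators}, Ann. of Math. {\bf 114} (1981), 519--567.

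\bibitem{RS} M.~Reed and B.~Simon, \emph{Methods of Modern Mathematical Physics, IV. Analysis of Operators}, Academic Press, 1978.

\bibitem{St} G.~Stolz, \emph{Spectral theory for slowly oscillating potentials II. Schr\"odinger operators}, Math. Nachr. {\bf 183} (1997), 275--294.

\bibitem{Va} A.~Vasy, \emph{Propagation of singularities in many-body scattering}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 34} (2001), 313--402.

\bibitem{We} J.~Weidmann, \emph{Zur Spektraltheorie von Sturm-Liouville-Operatoren}, Math. Z. {\bf 98} (1967), 268--302.

\bibitem{Wi} A.~J.~Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. {\bf 9} (1996), 1051--1094.

\bibitem{Wo} R.~Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. {\bf 159} (1993), 177--184.

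\bibitem{Ya} D.~Yafaev, \emph{Radiation conditions and scattering theory for $N$-particle Hamiltonians}, Comm. Math. Phys. {\bf 154} (1993), 523--554.

\end{thebibliography}

\end{document}
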